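\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tP}{\widetilde P}

\begin{document}
\title{\bf Traveling vortices in the Ginzburg-Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\textbf{Abstract}:
A background phase gradient pushes a vortex of the parabolic Ginzburg-Landau equation sideways. Matched asymptotics from around 1990 predict a steady motion whose speed $c$ is tied to the background wave number $q$ by $c\log(c_0/c)\approx 2q$. We prove that a traveling wave with exactly one vortex exists in the whole plane for every small $q$, and that it obeys this law with the predicted constant $c_0$. The wave is spectrally stable in an exponentially weighted space. The proof carries the $\Gamma$-convergence approach to traveling waves over from interfaces to point defects.
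\end{quote}

\section{Introduction}

Defects control the way an ordered medium relaxes. Dislocations adjust the spacing of convection rolls, and moving vortices degrade the current in a superfluid or a superconductor \cite{AK,CH}. The simplest model of these processes is the Ginzburg-Landau equation
\begin{equation}\label{GL}
A_t=\Delta A+A(1-|A|^2),\qquad A(z,t)\in\C,\quad z=(x,y)\in\R^2 .
\end{equation}
Its steady states include the plane waves $\sqrt{1-q^2}\,e^{iqy}$ with $|q|<1$, and the vortex $V=f(r)e^{i\theta}$, written in polar coordinates. The profile $f$ is increasing with $f(0)=0<f'(0)$, and $1-f=O(r^{-2})$, $f'=O(r^{-3})$ at infinity \cite{HH}. The energy of $V$ diverges logarithmically, and its finite part is
\begin{equation}\label{gamma0}
\gamma_0=\lim_{R\to\infty}\Big\{\int_{|z|<R}\Big(\frac{|\nabla V|^2}{2}+\frac{(1-|V|^2)^2}{4}\Big)-\pi\log R\Big\}.
\end{equation}

A vortex placed in a plane wave with $q\neq0$ feels a force perpendicular to the wave vector, the analogue of the Peach-Koehler force on a dislocation. Its response is not linear, because the friction coefficient $\int|V_x|^2$ is infinite. Bodenschatz, Pesch and Kramer \cite{BPK} and Pismen and Rodriguez \cite{PR} argued by matched asymptotics that the motion itself cuts off the divergence; see also \cite{Neu,AK}. They predicted a steadily traveling vortex whose speed $c$ satisfies, for small $q>0$,
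\begin{equation}\label{law}
c\log\frac{c_0}{c}\approx 2q,\qquad c_0=4\exp\Big(\frac{\gamma_0}{\pi}-\gamma_E\Big).
\end{equation}
Here $\gamma_E$ is Euler's constant, and numerically $c_0\approx3.29$.

The rigorous theory of vortex motion concerns the initial value problem in the limit of vanishing core size \cite{Lin,JS1,SS}. Closest to our setting, Bethuel, Orlandi and Smets \cite{BOS} found the drift caused by a phase gradient, and Tice \cite{Ti} and Serfaty and Tice \cite{ST} treated applied currents. These results give the motion to leading order in the logarithm, on bounded intervals of rescaled time. They produce no exact traveling wave and do not detect $c_0$. Exact traveling waves carrying a vortex pair are known for the conservative Gross-Pitaevskii equation \cite{BS,CP}. For a dissipative model, Haragus and Scheel \cite{HS} constructed traveling dislocations in a strip by center manifold reduction. To our knowledge, the existence of the traveling vortex of \eqref{GL} in the plane and the validity of \eqref{law} have remained open. We settle both questions.

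\begin{thm}\label{thm1}
There is a $q_0>0$ such that for every $q\in(0,q_0)$ equation \eqref{GL} has a smooth solution
\begin{equation}\label{ansatz}
A=\sqrt{1-q^2}\,e^{iqy}\,W(x-ct,y),\qquad c=c(q)>0,
\end{equation}
with the following properties.\\
(i) $W$ vanishes only at the origin, and has degree one there.\\
(ii) $|W|\to1$ and $\nabla W\to0$ as $|z|\to\infty$, and $\int e^{cx}(|W-1|^2+|\nabla W|^2)<\infty$.\\
(iii) As $q\to0$, we have $c\to0$ and
\[
\frac{2q}{c}=\log\frac{c_0}{c}+o(1).
\]
\end{thm}

Negative $q$ is covered by complex conjugation. By (ii), $W$ tends to $1$ at infinity in every half plane $x\ge x_0$. The phase change of $2\pi$ required by (i) is therefore carried by a wake behind the vortex. To describe it, let $K_0$ be the modified Bessel function and set
\begin{equation}\label{psi}
\psi=-e^{x/2}K_0(r/2),\qquad j_*=e^{-x}(-\psi_y,\psi_x).
\end{equation}
We write $\la a,b\ra=\mathrm{Re}(a\bar b)$ for $a,b\in\C$.

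\begin{thm}\label{thm2}
The waves of Theorem \ref{thm1} can be chosen so that the following also hold.\\
(i) There are constants $\vartheta_q$ such that $e^{-i\vartheta_q}W\to V$ in $C^1_{loc}$ as $q\to0$.\\
(ii) With $u(z)=W(z/c)$, for every $\delta>0$ we have $\int_{|z|>\delta}e^x|\la iu,\nabla u\ra-j_*|^2\to0$ as $q\to0$.\\
(iii) The linearization in the moving frame,
\[
{\cal L}\zeta=\Delta\zeta+c\zeta_x+2iq\zeta_y+(1-q^2)\big((1-|W|^2)\zeta-2\la W,\zeta\ra W\big),
\]
is self-adjoint in the real Hilbert space $L^2(e^{cx}dz;\C)$, and its spectrum lies in $(-\infty,0]$.
\end{thm}

The same profiles solve the equation with a complex relaxation constant,
\begin{equation}\label{mixed}
(\alpha+i\beta)A_t=\Delta A+A(1-|A|^2),\qquad \alpha>0,\ \beta\in\R,
\end{equation}
whose vortex dynamics was studied in \cite{KMMS,Mio}. In this case the vortex moves obliquely.

\begin{thm}\label{thm3}
Fix $\alpha>0$ and $\beta\in\R$. For every sufficiently small $\mathbf q\in\R^2\setminus\{0\}$, equation \eqref{mixed} has a solution $\sqrt{1-|\mathbf q|^2}\,e^{i\mathbf q\cdot z}W(z-\mathbf vt)$ in which $W$ has exactly one zero, of degree one, and $|W|\to1$, $\nabla W\to0$ at infinity. With $\mathbf v^\perp=(-v_2,v_1)$,
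\[
2\mathbf q=\alpha\Big(\log\frac{c_0}{\alpha|\mathbf v|}+o(1)\Big)\mathbf v^\perp-\beta\mathbf v\qquad\mbox{as }\mathbf q\to0 .
\]
\end{thm}

We make no claim about uniqueness, nonlinear stability, or wave numbers that are not small.

Our starting point is the work of Chen, Choi and Fusco \cite{CCF} on the FitzHugh-Nagumo system. They scale lengths by the speed, so that the wave is a critical point of a functional with the fixed weight $e^x$. They locate a minimizer by $\Gamma$-convergence, and determine the speed by requiring its weighted energy to vanish. The weighted formulation goes back to Heinze \cite{He}; see also \cite{LMN,Ri}, and \cite{CMN} for a sharp interface limit of scalar fronts. In our problem, substituting \eqref{ansatz} with $W(z)=w(cz)$ gives
\begin{equation}\label{TW}
\Delta w+w_x+i\lambda w_y+\e^{-2}w(1-|w|^2)=0,\qquad \e=\frac{c}{\sqrt{1-q^2}},\quad\lambda=\frac{2q}{c}.
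\end{equation}
The weight makes the energy of a single vortex finite, and \eqref{law} turns out to be the condition of zero weighted energy.

The main obstacle is that the weight hardly sees what happens far behind the vortex, and no comparison principle is available there. We modify the driving term so that it acts only on vortices near the origin. A monotonicity formula in the wake then shows that a minimizer does not feel the modification.

The paper is arranged as follows. Section \ref{sp} introduces the weighted spaces and splits the Jacobian into two parts. The functional is defined in Section \ref{var}, its limit is computed in Section \ref{conv}, and the minimizer of the limit is identified in Section \ref{min}. In Section \ref{vor} we show that the minimizers for small $\e$ are traveling waves with one vortex. Section \ref{speed} treats the speed and the stability, and completes the proofs of the theorems.

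\section{Weighted spaces and the Jacobian}\label{sp}

Throughout, $\e>0$ is small, $\ell=\log(1/\e)$, and $C$ denotes constants independent of $\e$. The disc of radius $\rho$ about $\xi$ is $B_\rho(\xi)$, and $B_\rho=B_\rho(0)$. Integrals with no domain are taken over $\R^2$. For $w:\R^2\to\C$ put
\[
e_\e(w)=\frac{|\nabla w|^2}{2}+\frac{(1-|w|^2)^2}{4\e^2},\quad j(w)=(j_1,j_2)=\la iw,\nabla w\ra,\quad Jw=\la iw_x,w_y\ra .
\]
Thus $Jw=\det\nabla w=\frac12\curl j(w)$.

Let $H^1_e=\{\zeta:\int e^x(|\zeta|^2+|\nabla\zeta|^2)<\infty\}$. The space $C_c^\infty$ is dense in $H^1_e$. If $\zeta\to0$ as $x\to+\infty$ on almost every horizontal line, then
\begin{equation}\label{poin}
\int e^x|\zeta|^2\le4\int e^x|\zeta_x|^2 .
\end{equation}
This is Young's inequality applied to $e^{x/2}\zeta(x,y)=-\int_x^\infty e^{(x-t)/2}e^{t/2}\zeta_x(t,y)\,dt$. By density \eqref{poin} holds on $H^1_e$. Define
\[
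E_\e(w)=\int e^xe_\e(w),\qquad P(w)=\int e^xJw,\qquad X=\{w\in1+H^1_e:\ E_\e(w)<\infty\}.
\]
The set $X$ does not depend on $\e$. For the translate $w^h=w(\cdot-h)$, $h=(h_1,h_2)$,
\begin{equation}\label{shift}
E_\e(w^h)=e^{h_1}E_\e(w),\qquad P(w^h)=e^{h_1}P(w).
\end{equation}

Fix a smooth $g\ge0$ on $[0,\infty)$, vanishing on $[1/4,\infty)$, with $\int_0^\infty g=1$. Let $b(s)=s^{-1}\int_0^sg$ and $a(s)=1-b(s)$. Both are smooth on $[0,\infty)$, and $b(s)=1/s$ for $s\ge1/4$. Since $\nabla|w|^2\times j(w)=2|w|^2Jw$ and $(sb)'=g$,
\begin{equation}\label{curl}
\curl\big(b(|w|^2)j(w)\big)=2g(|w|^2)Jw,\qquad \curl\big(a(|w|^2)j(w)\big)=2\big(1-g(|w|^2)\big)Jw .
\end{equation}
By approximation these identities hold in the sense of distributions for $w\in H^1_{loc}$. For $w\in X$ and $\eta\in C_c^\infty(\R^2)$ set
\[
N(w)=\int e^x\big(1-g(|w|^2)\big)Jw,\qquad M_\eta(w)=\int\eta\,g(|w|^2)Jw .
\]

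\begin{lemma}\label{lemJ}
Let $w\in X$.\\
(i) $|a(|w|^2)j(w)|\le C_1\e\,e_\e(w)$ and $N(w)=-\frac12\int e^xa(|w|^2)j_2$. In particular $|N(w)|\le C_1\e E_\e(w)$.\\
(ii) $|M_\eta(w)-\int\eta Jw|\le C_\eta\,\e E_\e(w)$, and $M_\eta$ is continuous under weak convergence in $H^1_{loc}$.\\
(iii) If $w$ is locally Lipschitz and $|w|\ge1/2$ outside an open disc $B$, then $\int g(|w|^2)Jw=\pi\deg(w,\partial B)$.\\
(iv) For $\zeta\in C_c^\infty$,
\[
M_\eta'(w)\zeta=\int g(|w|^2)\la i(\eta_xw_y-\eta_yw_x),\zeta\ra,\qquad N'(w)\zeta=\int e^x\big(1-g(|w|^2)\big)\la iw_y,\zeta\ra .
\]
\end{lemma}
\begin{proof}
We have $\sqrt s\,|a(s)|\le C|1-s|$ and $|1-|w|^2|\,|\nabla w|\le\sqrt2\,\e\,e_\e(w)$, which gives the pointwise bound in (i). The formula for $N$ follows from \eqref{curl} by integration by parts. There is no contribution from infinity, as $e^xa(|w|^2)j(w)$ and $e^xJw$ are integrable. The same argument with $\eta$ in place of $e^x$ gives the estimate in (ii).

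By \eqref{curl}, $M_\eta(w)=-\frac12\int b(|w|^2)(\eta_xj_2-\eta_yj_1)$. This is linear in $\nabla w$, and its coefficients are bounded continuous functions of $w$, so it is weakly continuous. Where $|w|\ge1/2$, the field $b(|w|^2)j(w)$ is the gradient of the phase, and (iii) follows from Stokes' theorem.

Finally, for smooth $w$ and a smooth function $G$ on $\C$,
\[
\frac{d}{dt}\Big|_{t=0}G(w+t\zeta)J(w+t\zeta)=\partial_x\big(G(w)\la i\zeta,w_y\ra\big)-\partial_y\big(G(w)\la i\zeta,w_x\ra\big).
\]
Integration by parts and approximation yield (iv).
\end{proof}

Next we record the properties of the field $j_*$ in \eqref{psi}. The function $K_0(r/2)$ solves $(\Delta-\frac14)K_0(r/2)=-2\pi\delta_0$, so $\curl j_*=\mathrm{div}(e^{-x}\nabla\psi)=2\pi\delta_0$. The standard expansions of $K_0$ give
\begin{align}
&-\psi=\log\frac4r-\gamma_E+O(r|\log r|),\qquad j_*=\frac{(-y,x)}{r^2}+O(|\log r|) &&\mbox{for } r\le\tfrac12,\label{near}\\
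&|\psi|\le Ce^{(x-r)/2},\qquad |j_*|\le Ce^{-(x+r)/2}&&\mbox{for } r\ge\tfrac12.\label{far}
\end{align}

\begin{lemma}\label{lemout}
Let $0<\rho\le1/2$. Let $k$ be a smooth curl-free field on $\{r\ge\rho\}$ with circulation $2\pi$ and $\int_{r>\rho}e^x|k|^2<\infty$. Then
\[
\int_{r>\rho}e^xk\cdot j_*=2\pi\Big(\log\frac4\rho-\gamma_E\Big)+O\Big(\rho|\log\rho|\int_{\partial B_\rho}|k|\Big).
\]
In particular $\frac12\int_{r>\rho}e^x|j_*|^2=\pi(\log\frac4\rho-\gamma_E)+O(\rho|\log\rho|)$.
\end{lemma}
\begin{proof}
Observe that $e^xk\cdot j_*=\curl(\psi k)$. By \eqref{far} and the Cauchy-Schwarz inequality, both $\psi k$ and its curl are integrable on $\{r>\rho\}$. The integral thus equals $-\int_{\partial B_\rho}\psi\,k\cdot\tau$, where $\tau$ is the counterclockwise unit tangent. Now use \eqref{near}. The last statement is the case $k=j_*$.
\end{proof}

\section{Variational formulation}\label{var}

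Equation \eqref{TW} is the Euler-Lagrange equation of $E_\e-\lambda P$. The term $P$ rewards a vortex of positive degree wherever it lies. To single out one vortex we cut off this reward, in the spirit of the penalization of del Pino and Felmer \cite{dPF}.

Fix $\varphi\in C_c^\infty(B_{1/2})$ with $0\le\varphi\le1$ and $\varphi=1$ on $B_{1/4}$. Let $m=\varphi e^x$ and
\[
\tP=N+M_m,\qquad Q=M_{ym},\qquad\Phi(p)=2p-\frac{p^2}{2\pi}.
\]
Note that $\tP(w)=P(w)$ whenever $|w|\ge1/2$ outside $B_{1/4}$. We minimize
\begin{equation}\label{I}
I_\e(w)=E_\e(w)-\ell\,\Phi(\tP(w))+\ell\,Q(w)^2
\end{equation}
over $X$. The concavity of $\Phi$ fixes the position of the vortex in $x$, and the last term fixes it in $y$. Let $\mu(\e)=\inf_XI_\e$. Then $\mu(\e)\le I_\e(1)=0$. Since $\Phi\le2\pi$, and $\Phi\ge0$ only on $[0,4\pi]$,
\begin{equation}\label{apriori}
I_\e(w)\le0\quad\Longrightarrow\quad E_\e(w)\le2\pi\ell,\quad0\le\tP(w)\le4\pi,\quad Q(w)^2\le2\pi .
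\end{equation}

\begin{lemma}\label{lemmin}
For small $\e$ the infimum $\mu(\e)$ is attained, and it is a continuous function of $\e$.
\end{lemma}
\begin{proof}
Take a minimizing sequence with $I_\e(w_n)\le0$. By \eqref{apriori} and \eqref{poin}, along a subsequence $w_n-1\rightharpoonup w-1$ in $H^1_e$, $E_\e(w_n)\to E_\infty$ and $N(w_n)\to N_\infty$. By Lemma \ref{lemJ}(i), the two functionals $E_\e\pm N/(C_1\e)$ have non-negative integrands that are convex in $\nabla w$. Hence they are weakly lower semicontinuous, as is $E_\e$. It follows that $w\in X$ and
\[
|N(w)-N_\infty|\le C_1\e\,(E_\infty-E_\e(w)).
\]
The terms $M_m$ and $Q$ pass to the limit. The number $\tP(w)$ lies within $O(\e\ell)$ of $[0,4\pi]$, where $|\Phi'|\le3$. Therefore
\[
I_\e(w)\le\mu(\e)-(1-3C_1\e\ell)(E_\infty-E_\e(w))\le\mu(\e),
\]
and $w$ is a minimizer. If $\ell'=\log(1/\e')$, then \eqref{apriori} gives
\[
\mu(\e')\le I_{\e'}(w)\le\mu(\e)+2\pi\ell\,|\e^2/\e'^2-1|+4\pi|\ell-\ell'| .
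\]
Exchanging $\e$ and $\e'$ proves the continuity.
\end{proof}

From now on $w_\e$ denotes any minimizer, and
\[
\lambda_\e=\ell\,\Phi'(\tP(w_\e)),\qquad\kappa_\e=2\ell\,Q(w_\e).
\]
Both numbers are $O(\ell)$ by \eqref{apriori}.

\begin{lemma}\label{lemEL}
The minimizer $w=w_\e$ is smooth. With $n=\lambda_\e(e^x-m)+\kappa_\e ym$, it satisfies
\begin{equation}\label{EL}
\Delta w+w_x+i\lambda_\e w_y+\e^{-2}w(1-|w|^2)=i\,g(|w|^2)e^{-x}(n_xw_y-n_yw_x).
\end{equation}
Moreover $|w|^2\le1+C\e^2\ell^2\le2$, and the functions $w(\xi+\e\,\cdot)$ are bounded in $C^{1,1/2}(B_1)$ uniformly in $\xi$ and $\e$. In particular $|\nabla w|\le C/\e$.
\end{lemma}
\begin{proof}
The weak form of \eqref{EL} follows from Lemma \ref{lemJ}(iv), and smoothness from the usual bootstrap. Since $e^{-x}|\nabla n|\le C\ell$,
\begin{equation}\label{pert}
\Delta w+\e^{-2}w(1-|w|^2)=F,\qquad|F|\le C\ell|\nabla w| .
\end{equation}
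Thus $s=|w|^2$ satisfies
\[
\tfrac12\Delta s=|\nabla w|^2+\e^{-2}s(s-1)+\la F,w\ra\ge\e^{-2}s(s-s_0),\qquad s_0=1+C\e^2\ell^2 .
\]
On $B_R(\xi)$ the function $Y=12\e^2R^2(R^2-|z-\xi|^2)^{-2}$ satisfies $\Delta Y\le2\e^{-2}Y^2$ and is infinite at the boundary. The maximum principle gives $s-s_0\le Y$, and $R\to\infty$ yields $s(\xi)\le s_0$. The remaining bound is the interior $W^{2,4}$ estimate for \eqref{pert} after rescaling by $\e$.
\end{proof}

\section{$\Gamma$-convergence}\label{conv}

We use the following theorem of Jerrard and Soner \cite{JS2}; see also \cite{ABO}.

\begin{thm}\label{JS}
Let $D$ be a disc and suppose $\int_De_\e(v_\e)\le C\ell$ along a sequence $\e\to0$. Then there are finitely many distinct points $z_i\in D$ and non-zero integers $d_i$ such that, along a subsequence, $Jv_\e\to\pi\sum d_i\delta_{z_i}$ in the sense of distributions in $D$. Moreover, for every disc $D'\subset D$,
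\[
\liminf\ \ell^{-1}\int_{D'}e_\e(v_\e)\ge\pi\sum_{z_i\in D'}|d_i| .
\]
\end{thm}

For a locally finite sum $\nu=\sum d_i\delta_{z_i}$, with distinct points $z_i=(x_i,y_i)$ and non-zero integers $d_i$, define the limiting functional
\[
I^*(\nu)=\pi\sum_i|d_i|e^{x_i}-\Phi\Big(\pi\int m\,d\nu\Big)+\Big(\pi\int ym\,d\nu\Big)^2 .
\]

\begin{lemma}[compactness and liminf inequality]\label{leminf}
Let $v_\e\in X$ and $I_\e(v_\e)\le0$ along a sequence $\e\to0$. Along a subsequence, $Jv_\e\to\pi\nu$ in the sense of distributions for some $\nu$ as above, and
\[
\tP(v_\e)\to\pi\int m\,d\nu,\qquad Q(v_\e)\to\pi\int ym\,d\nu .
\]
For every open set $D$,
\begin{equation}\label{localinf}
\liminf\ \ell^{-1}\int_De^xe_\e(v_\e)\ge\pi\sum_{z_i\in D}|d_i|e^{x_i}.
\end{equation}
Consequently $\liminf\ell^{-1}I_\e(v_\e)\ge I^*(\nu)$.
\end{lemma}
\begin{proof}
By \eqref{apriori}, Theorem \ref{JS} applies on every disc, and a diagonal argument produces $\nu$. The limits of $\tP$ and $Q$ follow from Lemma \ref{lemJ}(i) and (ii), because $\e E_\e(v_\e)\to0$. To obtain \eqref{localinf}, apply Theorem \ref{JS} on small disjoint discs about finitely many of the $z_i$, and let the radii tend to zero.
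\end{proof}

The limsup inequality is needed only at $\nu=\delta_0$. We prove it there with the accuracy required to identify $c_0$.

\begin{lemma}[limsup inequality]\label{lemsup}
There are $v_\e\in X$ such that
\[
E_\e(v_\e)=\pi\log\frac{c_0}{\e}+o(1),\qquad\tP(v_\e)=\pi+O(\e\ell),\qquad Q(v_\e)=O(\e).
\]
Consequently
\begin{equation}\label{upper}
\mu(\e)\le-\frac\pi2\,\ell+\pi\log c_0+o(1).
\end{equation}
\end{lemma}
\begin{proof}
Since $\curl j_*=2\pi\delta_0$, there is a smooth map $u_*:\R^2\setminus\{0\}\to S^1$ of degree one with $j(u_*)=j_*$. By \eqref{far}, $|j_*|\le Ce^{-x}$ for $x\ge1$. Hence $u_*$ has the same limit as $x\to+\infty$ on all horizontal lines, and we normalize this limit to be $1$. Let $R=\e^{-1/2}$, $\rho=\e R$ and
\[
v_\e=\min\{1,f(r/\e)/f(R)\}\,u_* .
\]
This function is locally Lipschitz, with $|\nabla v_\e|\le C/\e$ in $B_\rho$, and it belongs to $X$ by \eqref{poin}.

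In $B_\rho$ we have $e^x=1+O(\rho)$ and $|j_*|^2=r^{-2}+O(|\log r|/r)$. Together with $f(R)=1-O(R^{-2})$ and \eqref{gamma0}, this gives
\[
\int_{B_\rho}e^xe_\e(v_\e)=\int_{B_R}e_1\big(V/f(R)\big)+o(1)=\pi\log\frac\rho\e+\gamma_0+o(1).
\]
Outside $B_\rho$ we have $e_\e(v_\e)=|j_*|^2/2$. By Lemma \ref{lemout} this region contributes $\pi(\log\frac4\rho-\gamma_E)+o(1)$. The sum is $\pi\log(c_0/\e)+o(1)$.

The function $g(|v_\e|^2)Jv_\e$ is supported in $B_{C\e}$, is bounded by $C\e^{-2}$, and has integral $\pi$ by Lemma \ref{lemJ}(iii). Thus $M_m(v_\e)=\pi+O(\e)$ and $Q(v_\e)=O(\e)$, while $N(v_\e)=O(\e\ell)$. Finally \eqref{upper} follows from $\Phi(\pi)=3\pi/2$.
\end{proof}

\section{Minimizer for $I^*$}\label{min}

\begin{lemma}\label{lemstar}
$I^*(\nu)\ge-\pi/2$, with equality if and only if $\nu=\delta_0$.
\end{lemma}
\begin{proof}
Let $S=\pi\sum|d_i|e^{x_i}$ and $p=\pi\int m\,d\nu$, so that $p\le S$. Then
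\[
I^*(\nu)+\frac\pi2=(S-p)+\frac{(p-\pi)^2}{2\pi}+\Big(\pi\int ym\,d\nu\Big)^2\ge0 ,
\]
and all three terms vanish for $\nu=\delta_0$. Conversely, if they vanish, then $d_i>0$ and $\varphi(z_i)=1$ for every $i$, and $\sum d_ie^{x_i}=1$. Each $z_i$ lies in $B_{1/2}$, so $e^{x_i}>e^{-1/2}>1/2$. There is therefore only one point, with $d_1=1$ and $x_1=0$. The last term gives $y_1=0$.
\end{proof}

\begin{lemma}\label{lemconc}
As $\e\to0$, we have $Jw_\e\to\pi\delta_0$ in the sense of distributions and $\tP(w_\e)\to\pi$. For every $\delta>0$,
\begin{equation}\label{conc}
\int_{r>\delta}e^xe_\e(w_\e)=o(\ell),\qquad\int_{B_1}e_\e(w_\e)=(\pi+o(1))\ell .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{upper} and Lemma \ref{leminf}, every subsequential limit $\nu$ satisfies $I^*(\nu)\le-\pi/2$. Hence $\nu=\delta_0$, $\tP(w_\e)\to\pi$ and $Q(w_\e)\to0$. Using \eqref{upper} once more, $E_\e(w_\e)\le(\pi+o(1))\ell$. By \eqref{localinf}, each $B_\delta$ already contains weighted energy at least $(\pi-o(1))\ell$. This proves the first part of \eqref{conc}. The second follows since $e^x=1+O(\delta)$ on $B_\delta$.
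\end{proof}

\section{Traveling vortex}\label{vor}

Because of the weight, \eqref{conc} does not exclude further vortices far to the left. The next lemma removes the weight there. It rests on a Hamiltonian identity of the type studied in \cite{Gui}.

\begin{lemma}\label{lemwake}
For small $\e$ and all $\sigma\le-1$,
\[
\int_{\sigma-1<x<\sigma}e_\e(w_\e)+\int_{x<-1}|\partial_xw_\e|^2\le C\int_{x<-1}e^xe_\e(w_\e)=o(\ell).
\]
\end{lemma}
\begin{proof}
Write $w=w_\e$. In the half plane $x<-1/2$ we have $m=0$, and \eqref{EL} is the Euler-Lagrange equation of the density $e^x\Lambda$, where
\[
\Lambda=e_\e(w)+\tfrac12\lambda_\e\,a(|w|^2)j_2 .
\]
By Lemma \ref{lemJ}(i), $\frac12e_\e(w)\le\Lambda\le2e_\e(w)$ for small $\e$. Since $\Lambda$ has no explicit dependence on $x$, multiplying the equation by $w_x$ gives
\[
\partial_x\big[e^x(\Lambda-|w_x|^2)\big]-\partial_y\big[e^x\big(\la w_x,w_y\ra+\tfrac12\lambda_\e a(|w|^2)j_1\big)\big]=e^x\Lambda .
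\]
The two brackets and the right side are bounded by $Ce^xe_\e(w)$, hence integrable. Set
\[
Z(x)=\int_\R\Lambda\,dy,\qquad Y(x)=\int_\R|w_x|^2\,dy,\qquad\Psi(\sigma)=\int_{-\infty}^\sigma e^{x-\sigma}Z(x)\,dx .
\]
Integrating in $y$ with a cutoff, we find $(e^x(Z-Y))'=e^xZ=(e^x\Psi)'$ in the sense of distributions on $(-\infty,-1/2)$. The function $e^x(Z-Y)$ is integrable and $e^x\Psi\to0$ as $x\to-\infty$, so the constant of integration is zero. Thus $Z-Y=\Psi$ almost everywhere, and
\[
\Psi'=Z-\Psi=Y\ge0 .
\]
Since $\Psi\ge0$, both $\Psi(\sigma)$ and $\int_{-\infty}^{-1}Y$ are at most $\Psi(-1)\le C\int_{x<-1}e^xe_\e(w)$. The energy in the strip $\sigma-1<x<\sigma$ is at most $C\Psi(\sigma)$, and \eqref{conc} completes the proof.
\end{proof}

Combining Lemma \ref{lemwake} with \eqref{conc}, we obtain for every $\delta>0$
\begin{equation}\label{uloc}
\sup_\xi\int_{B_{1/2}(\xi)}e_\e(w_\e)\le C\ell,\qquad\sup_\xi\int_{B_{1/2}(\xi)\setminus B_\delta}e_\e(w_\e)=o(\ell).
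\end{equation}
We now count the vortices with the Pohozaev identity, as in \cite{BBH,St}. Let
\[
T(\xi,r)=\frac1{2\e^2}\int_{B_r(\xi)}(1-|w_\e|^2)^2 .
\]

\begin{lemma}\label{lempoh}
For all $\xi\in\R^2$ and $0<r_1<r_2\le\ell^{-3}$,
\[
\int_{r_1<|z-\xi|<r_2}e_\e(w_\e)\ge T(\xi,r_1)\log\frac{r_2}{r_1}-\frac C\ell .
\]
\end{lemma}
\begin{proof}
Multiply \eqref{pert} by $(z-\xi)\cdot\nabla w_\e$ and integrate over $B_r(\xi)$. With $\partial_r$ the radial derivative about $\xi$, this gives
\[
T(\xi,r)=r\int_{\partial B_r(\xi)}\big(e_\e(w_\e)-|\partial_rw_\e|^2\big)+\int_{B_r(\xi)}\la F,(z-\xi)\cdot\nabla w_\e\ra .
\]
By \eqref{uloc} the last term is at most $Cr\ell^2$. Divide by $r$, integrate over $(r_1,r_2)$, and use that $T$ is non-decreasing in $r$.
\end{proof}

The cores are identified by the following two classical results. The first is due to Brezis, Merle and Rivi\`ere \cite{BMR}, the second to Mironescu \cite{Mir}.

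\begin{thm}\label{entire}
Let $U$ be a smooth solution of $\Delta U+U(1-|U|^2)=0$ in $\R^2$, and let $T_U=\frac12\int(1-|U|^2)^2$.\\
(i) Either $T_U=\infty$, or $T_U=\pi d^2$ for an integer $d$.\\
(ii) If $T_U=\pi$, then $U$ is a translate of $e^{i\vartheta}V$ or of $e^{i\vartheta}\overline V$ for some constant $\vartheta$.
\end{thm}

\begin{lemma}\label{lemcore}
Suppose $|w_\e(\xi_\e)|\le3/4$ along a sequence $\e\to0$.\\
(i) $\xi_\e\to0$, and a subsequence of $w_\e(\xi_\e+\e\,\cdot)$ converges in $C^1_{loc}$ to a solution $U$ as in Theorem \ref{entire} with $T_U=\pi$.\\
(ii) If also $|w_\e(\xi_\e')|\le3/4$, then $|\xi_\e-\xi_\e'|=O(\e)$.
\end{lemma}
\begin{proof}
By Lemma \ref{lemEL} and \eqref{pert}, every subsequence has a further subsequence along which $w_\e(\xi_\e+\e\,\cdot)$ converges in $C^1_{loc}$ to an entire solution $U$. As $|U(0)|\le3/4$, Theorem \ref{entire}(i) gives $T_U\ge\pi$. Let $r_*=\ell^{-3}$. Apply Lemma \ref{lempoh} with $r_1=R\e$ and $r_2=r_*$, and let first $\e\to0$ and then $R\to\infty$. We obtain
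\[
\liminf\ \ell^{-1}\int_{B_{r_*}(\xi_\e)}e_\e(w_\e)\ge T_U\ge\pi .
\]
By \eqref{uloc} this forces $\xi_\e\to0$, and then \eqref{conc} gives $T_U\le\pi$. This proves (i).

If (ii) fails, then $d_\e=|\xi_\e-\xi_\e'|$ satisfies $d_\e/\e\to\infty$ along a subsequence. By (i) we may assume that $T(\xi_\e,R\e)$ and $T(\xi_\e',R\e)$ are both at least $3\pi/4$, for some fixed $R$.

When $d_\e\ge r_*/2$, the discs of radius $r_*/4$ about the two points are disjoint. By Lemma \ref{lempoh} they carry together an energy of at least $(3\pi/2-o(1))\ell$.

When $d_\e<r_*/2$, use the two discs of radius $d_\e/2$ and the annulus $2d_\e<|z-\xi_\e|<r_*$. These three sets are disjoint, and $T(\xi_\e,2d_\e)\ge3\pi/2$. Their total energy is at least
\[
\frac{3\pi}2\log\frac{d_\e}{2R\e}+\frac{3\pi}2\log\frac{r_*}{2d_\e}-o(1)=\Big(\frac{3\pi}2-o(1)\Big)\ell .
\]
In both cases the sets lie in $B_1$, and \eqref{conc} is contradicted.
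\end{proof}

\begin{lemma}\label{lemzero}
There is an $R_0$ such that, for small $\e$, the function $w_\e$ has exactly one zero $z_\e$, of degree one, and $|w_\e|>3/4$ outside $B_{R_0\e}(z_\e)\subset B_{1/8}$. Moreover $z_\e\to0$, and $e^{-i\vartheta_\e}w_\e(z_\e+\e\,\cdot)\to V$ in $C^1_{loc}$ for suitable constants $\vartheta_\e$.
\end{lemma}
\begin{proof}
By Lemma \ref{lemcore}(i), $|w_\e|>3/4$ outside $B_{1/8}$ for small $\e$. By Lemma \ref{lemJ} and Lemma \ref{lemconc},
\[
\pi\deg(w_\e,\partial B_{1/8})=M_\varphi(w_\e)=\int\varphi Jw_\e+O(\e\ell)\to\pi .
\]
The degree is thus one, and $w_\e$ has a zero $z_\e$. Lemma \ref{lemcore} shows that $z_\e\to0$ and provides $R_0$.

Any limit $U$ of $w_\e(z_\e+\e\,\cdot)$ satisfies $T_U=\pi$, vanishes at the origin, and has degree one on $\partial B_{R_0}$. By Theorem \ref{entire}(ii), $U=e^{i\vartheta}V$. The only zero of $V$ is non-degenerate. Convergence in $C^1(\overline{B_{R_0}})$ therefore shows that $z_\e$ is the only zero of $w_\e$ when $\e$ is small.
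\end{proof}

We can now remove the modification. If $v\in X$, $|v|\ge1/2$ outside $B_{1/8}$ and $|h|<1/8$, then $\varphi=1$ on the support of $g(|v^h|^2)$. Hence
\begin{equation}\label{shift2}
\tP(v^h)=e^{h_1}P(v),\qquad Q(v^h)=e^{h_1}\big(Q(v)+h_2M_m(v)\big).
\end{equation}

\begin{lemma}\label{lemsol}
For small $\e$, the minimizer $w_\e$ solves \eqref{TW} with $\lambda=\lambda_\e$, and
\begin{equation}\label{zero}
Q(w_\e)=0,\qquad E_\e(w_\e)-\lambda_\e P(w_\e)=0 .
\end{equation}
The number $\lambda_\e$ is positive, does not depend on the choice of the minimizer, and is continuous in $\e$. Furthermore
\begin{equation}\label{lamup}
\lambda_\e\le\log\frac{c_0}\e+o(1).
\end{equation}
\end{lemma}
\begin{proof}
The function $h\mapsto I_\e(w_\e^h)$ is minimal at $h=0$, and it is given explicitly by \eqref{shift} and \eqref{shift2}. Its derivative in $h_2$ is $2\ell\,Q(w_\e)M_m(w_\e)$. Since $M_m(w_\e)\to\pi$, we get $Q(w_\e)=0$ and $\kappa_\e=0$. The derivative in $h_1$ then gives the second identity in \eqref{zero}. Now $n=0$ on $B_{1/4}$ and $g(|w_\e|^2)=0$ outside $B_{1/8}$, so the right side of \eqref{EL} vanishes identically.

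Let $p=P(w_\e)=\pi+o(1)$. Then $\lambda_\e=\ell(2-p/\pi)>0$, and by \eqref{zero}
\[
\mu(\e)=\ell\big(p\,\Phi'(p)-\Phi(p)\big)=-\frac{\ell p^2}{2\pi}.
\]
Eliminating $p$, we obtain
\[
\lambda_\e=2\ell-\sqrt{-2\ell\mu(\e)/\pi}\,.
\]
The remaining assertions follow from Lemma \ref{lemmin} and \eqref{upper}.
\end{proof}

\begin{lemma}\label{leminfty}
For each small $\e$, $|w_\e|\to1$ and $\nabla w_\e\to0$ as $|z|\to\infty$.
\end{lemma}
\begin{proof}
Fix $\e$ and let $|\xi_n|\to\infty$. By elliptic estimates, a subsequence of $w_\e(\xi_n+\cdot)$ converges in $C^2_{loc}$ to a solution $v$ of \eqref{TW} with bounded derivatives and $|v|\ge3/4$. It suffices to show that $v$ is a constant of modulus one.

If the first coordinates of $\xi_n$ are bounded below, this follows from $E_\e(w_\e)<\infty$. Otherwise we may assume that they tend to $-\infty$. By Lemma \ref{lemwake}, $v$ then depends only on $y$ and $\int_\R e_\e(v)\,dy<\infty$. Hence $v'\to0$ and $|v|\to1$ as $y\to\pm\infty$. The equation $v''+i\lambda_\e v'+\e^{-2}v(1-|v|^2)=0$ has the first integrals
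\[
|v'|^2=\frac{(1-|v|^2)^2}{2\e^2},\qquad\la iv,v'\ra=\frac{\lambda_\e}2(1-|v|^2).
\]
If $|v|\not\equiv1$, then $|v|^2$ has an extreme value $s\ne1$. At that point $s|v'|^2=\la iv,v'\ra^2$, which gives $s=\e^2\lambda_\e^2/2$. For small $\e$ this contradicts $|v|\ge3/4$. Thus $|v|\equiv1$ and $v'\equiv0$.
\end{proof}

\section{Speed and stability}\label{speed}

Let $u_\e=w_\e(z_\e+\cdot)$. This is a solution of \eqref{TW} in $X$ whose zero is at the origin.

\begin{lemma}\label{lemspeed}
As $\e\to0$, we have $\lambda_\e=\log(c_0/\e)+o(1)$, and $\int_{r>\delta}e^x|j(u_\e)-j_*|^2\to0$ for every $\delta>0$.
\end{lemma}
\begin{proof}
The function $g(|u_\e|^2)Ju_\e$ is supported in $B_{R_0\e}$, is bounded by $C\e^{-2}$, and has integral $\pi$. Hence $P(u_\e)=\pi+O(\e\ell)$ by Lemma \ref{lemJ}(i). It follows from \eqref{shift} and \eqref{zero} that
\begin{equation}\label{Elam}
\pi\lambda_\e=E_\e(u_\e)+o(1).
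\end{equation}
Fix $R\ge R_0$. By Lemma \ref{lemzero},
\begin{equation}\label{inner}
\int_{B_{R\e}}e^xe_\e(u_\e)\to\int_{B_R}e_1(V).
\end{equation}

Outside $B_{R\e}$ write $s=|u_\e|^2\in[\frac12,2]$ and $j=j(u_\e)$. The field $k=j/s$ is the gradient of the phase. It satisfies the hypotheses of Lemma \ref{lemout} with $\rho=R\e$, and $\int_{\partial B_\rho}|k|\le CR$. We have
\[
\frac{|\nabla u_\e|^2}2\ge\frac{|j|^2}{2s}=\frac{|j-j_*|^2}{2s}+k\cdot j_*-\frac{|j_*|^2}{2s},
\]
and
\[
\frac{|j_*|^2}{2s}\le\frac{|j_*|^2}2+|1-s|\,|j_*|^2\le\frac{|j_*|^2}2+\frac{(1-s)^2}{4\e^2}+\e^2|j_*|^4 .
\]
Therefore
\[
e_\e(u_\e)\ge\frac14|j-j_*|^2+k\cdot j_*-\frac{|j_*|^2}2-\e^2|j_*|^4 .
\]
By \eqref{near} and \eqref{far}, $\e^2\int_{r>R\e}e^x|j_*|^4\le CR^{-2}+C\e^2$, with $C$ independent of $R$. Lemma \ref{lemout} now gives
\[
\int_{r>R\e}e^xe_\e(u_\e)\ge\frac14\int_{r>R\e}e^x|j-j_*|^2+\pi\Big(\log\frac4{R\e}-\gamma_E\Big)-\frac C{R^2}-o(1).
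\]
Add \eqref{inner} and use \eqref{Elam} and \eqref{gamma0}. For every $\delta>0$ we arrive at
\[
\pi\Big(\lambda_\e-\log\frac{c_0}\e\Big)\ge\frac14\int_{r>\delta}e^x|j-j_*|^2-\omega(R)-o(1),
\]
where $\omega(R)\to0$ as $R\to\infty$. Letting $\e\to0$ and then $R\to\infty$, and comparing with \eqref{lamup}, we obtain both assertions.
\end{proof}

\begin{lemma}\label{lemstab}
For small $\e$ and all $\zeta\in H^1_e$,
\[
\int e^x\Big\{|\nabla\zeta|^2-\lambda_\e\la i\zeta_y,\zeta\ra+\e^{-2}\big(2\la u_\e,\zeta\ra^2-(1-|u_\e|^2)|\zeta|^2\big)\Big\}\ge0 .
\]
\end{lemma}
\begin{proof}
By translation and density, it is enough to prove this for $w_\e$ in place of $u_\e$ and for $\zeta\in C_c^\infty$. Let $v=w_\e+t\zeta$. For small $|t|$ we have $|v|\ge1/2$ outside $B_{1/8}$. The numbers
\[
h_1=\log\frac{P(w_\e)}{P(v)},\qquad h_2=-\frac{Q(v)}{M_m(v)}
\]
tend to zero with $t$. By \eqref{shift2}, $\tP(v^h)=P(v^h)=P(w_\e)$ and $Q(v^h)=0$. The inequality $I_\e(v^h)\ge I_\e(w_\e)$ thus reduces to
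\[
E_\e(v^h)\ge E_\e(w_\e)=\lambda_\e P(v^h).
\]
By \eqref{shift}, $(E_\e-\lambda_\e P)(w_\e+t\zeta)\ge0$ for small $|t|$, with equality at $t=0$. The second derivative at $t=0$ is therefore non-negative, and it is the stated integral.
\end{proof}

\noindent{\em Proof of Theorems \ref{thm1} and \ref{thm2}.}
Choose $\e_0$ so that the preceding lemmas hold on $(0,\e_0]$. The function $\e\mapsto\e\lambda_\e/2$ is continuous and positive there, and tends to zero with $\e$. For every small $q>0$, the intermediate value theorem gives an $\e\in(0,\e_0]$ such that
\[
\frac{\e\lambda_\e}2=\frac q{\sqrt{1-q^2}},
\]
and necessarily $\e\to0$ as $q\to0$. Put $c=\e\sqrt{1-q^2}$ and $W(z)=u_\e(cz)$. Then $\lambda_\e=2q/c$, so \eqref{ansatz} solves \eqref{GL} by Lemma \ref{lemsol}.

Theorem \ref{thm1}(i) and Theorem \ref{thm2}(i) follow from Lemma \ref{lemzero}. Theorem \ref{thm1}(ii) follows from Lemma \ref{leminfty} and $u_\e\in X$. Since $c/\e\to1$, Lemma \ref{lemspeed} gives Theorem \ref{thm1}(iii) and Theorem \ref{thm2}(ii).

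After rescaling, the quadratic form of $-{\cal L}$ is a positive multiple of the form in Lemma \ref{lemstab}. This form is symmetric, because the weight does not depend on $y$. It is closed on $H^1_e$, because its lower order terms have bounded coefficients. It is non-negative, and Theorem \ref{thm2}(iii) follows. \hfill$\Box$

\medskip
\noindent{\em Proof of Theorem \ref{thm3}.}
We look for a solution with $\mathbf v=(v,0)$, $v>0$, and $W(z)=u_\e(\alpha vz)$. Substitution in \eqref{mixed} leads to
\[
\Delta u_\e+\partial_xu_\e+\frac i{\alpha v}(2\mathbf q+\beta\mathbf v)\cdot\nabla u_\e+\frac{1-|\mathbf q|^2}{\alpha^2v^2}\,u_\e(1-|u_\e|^2)=0 .
\]
This is \eqref{TW} with $\lambda=\lambda_\e$, provided that
\[
\alpha v=\e\sqrt{1-|\mathbf q|^2},\qquad2\mathbf q=\alpha\lambda_\e\mathbf v^\perp-\beta\mathbf v .
\]
These relations can be met exactly when
\[
\frac{|\mathbf q|}{\sqrt{1-|\mathbf q|^2}}=\frac\e2\sqrt{\lambda_\e^2+\beta^2/\alpha^2}\,.
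\]
As before, every small value of $|\mathbf q|>0$ is attained, with $\e\to0$ as $|\mathbf q|\to0$. Equation \eqref{mixed} is invariant under rotations, so every direction of $\mathbf q$ is attained as well. Lemmas \ref{lemzero}, \ref{leminfty} and \ref{lemspeed} give the stated properties. \hfill$\Box$

\end{document}
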